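\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\RRb}{\bar{\mathcal{R}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\begin{document}

\title{Targeted estimation of full-data means under non-monotone
missingness at random}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent This paper determines how much smoothness is needed for
root-$n$ estimation of a mean when the coordinates of a continuous
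random vector are missing at random in arbitrary patterns. Existing
estimators that work under minimal smoothness require nested patterns.
Without nesting, the target is not a sequence of observed-data
regressions and the efficient influence curve has no closed form.

Let the full-data density have H\"older smoothness $\alpha$ and the
missingness mechanism smoothness $\beta$, and let $d^*$ be the largest
number of coordinates seen in an incomplete record. We turn the exact
second-order expansion of the problem into a fixed point equation for
the two factors of the likelihood, and solve it by iterating targeting
steps on independent subsamples.

For $\alpha,\beta>0$ we show that the root-$n$ rate is attainable if and
only if $\alpha+\beta\ge d^*/2$. The resulting substitution estimator is
efficient when the inequality is strict. Efficiency is also attainable
with no smoothness of the mechanism, provided that $\alpha>d^*/2$, and
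this exponent cannot be lowered.
\end{abstract}

\section{Introduction}

We observe $n$ independent copies of $O=(R,X_R)$, where $X$ is a random
vector in $[0,1]^d$ and $R$ is the random set of its coordinates that are
recorded. The data are missing at random (MAR) in the sense of
\citet{rubin}, and the possible values of $R$ need not be ordered by
inclusion. The parameter of interest is the full-data mean
$\Psi(P)=\EE f(X)$ of a known function $f$. Our aim is to find out when
it can be estimated at the rate $n^{-1/2}$, and efficiently, if neither
the law of $X$ nor the missingness mechanism is parametric.

The information bound for this problem goes back to \citet{rrz}; see also
\citet{vdlr} and \citet{tsiatis}. The efficient influence curve solves an
integral equation that involves the mechanism, which is notoriously hard
to model when the patterns are not nested \citep{robinsgill}.
\citet{chen} and \citet{sun} construct estimators from parametric working
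models. \citet{berrett} gives efficient nonparametric estimators for data
missing completely at random. For general non-monotone MAR,
\citet{cherief} obtain nearly optimal rates for the full-data density.
These works leave open how much smoothness root-$n$ estimation of a mean
requires. Some is necessary \citep{robinsritov}.

The answer is known when there is one incomplete pattern. The lower bound
is due to \citet{robins09}, and it is attained by higher-order influence
functions \citep{robins08,liu}. That approach has been extended to
monotone missingness \citep{robins16} and to implicitly defined treatment
parameters \citep{zhang}; \citet{wang} review higher-order estimators.
To our knowledge there is no such result for non-monotone patterns. We
supply it for every family of patterns. The threshold is
$\alpha+\beta=d^*/2$, where $\alpha$ and $\beta$ are the smoothness of the
density and of the mechanism, and $d^*$ is the size of the largest
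incomplete pattern. Thus the lack of nesting does not raise the threshold
above what this one pattern forces by itself.

Our approach has parallels with the analysis of continuous-time targeted minimum
loss-based estimation by \citet{rgv}. They factorize the likelihood into
a part $Q$ that determines the target and a part $G$ that determines what
is observed. The Duhamel equation for product integrals
\citep{gilljohansen} then gives an exact expansion in which the errors in
$Q$ and $G$ enter the remainder only as a product, and the initial
estimator is corrected by iterating separate targeting steps
\citep[see also][]{vdlrubin}. Our setting has no
time ordering, and we use an
induction over subsets of coordinates. A telescoping identity is applied to
the whole observed density, where it becomes a fixed point equation for
both factors, so that each targeting step removes one more order of the
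remainder.

Estimating a product without bias from independent subsamples is an idea
of earlier work \citep{neweyrobins,mcclean,koltchinskii}, as is targeting
to higher order \citep{hotmle}. Our lower bound adapts the construction
of \citet{robins09}. The new elements are a supremum norm bound for the
inverse information operator that needs no smoothness, and a recursion
over polynomial degrees that keeps the bias at the product of the two
approximation errors. The variance of the recursion is governed by $d^*$,
although one of its unknowns is a function of all $d$ coordinates.

\subsection{Motivating applications}

Non-monotone patterns arise when participants in a cohort miss a visit
and later return, or when different laboratory values are absent from
different health records. MAR is the usual justification for multiple
imputation and likelihood analyses of such data. Those analyses
deliberately leave the mechanism unmodelled, which makes the case
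$\beta=0$ below of particular interest.

The difficulty is visible with two measurements. Suppose that only $X_1$
is recorded with probability $a_1(X_1)$, and only $X_2$ with probability
$a_2(X_2)$. Complete records have density proportional to
$p(x)\{1-a_1(x_1)-a_2(x_2)\}$. Regressing either measurement on the other
among complete records is therefore biased, and sequential regression has
no place to start. Our results give an efficient estimator of any bounded
moment in this example for arbitrary measurable $a_1,a_2$, as soon as the
density $p$ has smoothness above $1/2$ and Assumption~\ref{ass:pos} below
holds.

\subsection{Organization of article}

Section~\ref{sec:problem} sets up the model and the canonical gradient.
Section~\ref{sec:fixed} derives the fixed point equation, and
Section~\ref{sec:thm} states the main results. The estimator is built in
Sections~\ref{sec:initial} and~\ref{sec:targeting}.
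Section~\ref{sec:inference} treats inference and
Section~\ref{sec:discussion} lists what remains open. The appendices
contain the proofs.

\section{Formulation of the statistical estimation problem}
\label{sec:problem}

\subsection{Notation and setup}

Write $o=\{1,\dots,d\}$ for the complete pattern. Let $\RR$ be a family of
proper subsets of $o$, put $\RRb=\RR\cup\{o\}$, and assume that
\[
  d^*=\max_{r\in\RR}|r|\ge1 .
\]
All functions are regarded as functions on $[0,1]^d$. An
\emph{$r$-function} depends on $x_r$ only. The operator $M_r$ integrates
out the coordinates outside $r$, so that $M_o$ is the identity and
$M_rM_s=M_{r\cap s}$.

An \emph{array} is a tuple $z=(z_r)_{r\in\RRb}$ in which $z_r$ is an
$r$-function. A \emph{mechanism} is an array of nonnegative functions with
sum one, and a \emph{contrast} is an array with sum zero. For tuples of
functions, $\|\cdot\|_\infty$ is the largest essential supremum, while
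$\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to the direct sum of
the Lebesgue $L_2$ spaces. Operators on functions act on tuples entry by
entry.

\begin{assumption}[Missingness at random]
There is a mechanism $\pi$ such that $P(R=r\mid X)=\pi_r(X)$ for all
$r\in\RRb$.
\end{assumption}

For a function $u$ and an array $v$, define the bilinear map
\[
  B(u,v)=(v_r\,M_ru)_{r\in\RRb}.
\]
If $X$ has density $p$, then $O$ has density $\omega=B(p,\pi)$. Here $p$
is the $Q$-part of the likelihood and $\pi$ is the $G$-part.

\subsection{Statistical model}

Fix $c\in(0,1/4]$ and $L\ge2$. For $s>0$, let $\HH^s(L)$ consist of the
functions whose partial derivatives of order at most $\lceil s\rceil-1$
are bounded by $L$, those of the highest order being H\"older continuous
with exponent $s-\lceil s\rceil+1$ and constant $L$. Let $\HH^0(L)$
consist of all measurable functions bounded by $L$.

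\begin{assumption}[Positivity]\label{ass:pos}
We have $c\le p\le1/c$ and $\pi_o\ge c$.
\end{assumption}

For $\alpha>0$ and $\beta\ge0$, the model $\MM(\alpha,\beta)$ consists of
the laws of $O$ that satisfy both assumptions with $p\in\HH^\alpha(L)$ and
$\pi_r\in\HH^\beta(L)$ for all $r\in\RR$. The value $\beta=0$ places no
further restriction on the mechanism.

\subsection{Target parameter}

Fix $f\in\HH^\beta(L_f)$ for some $L_f<\infty$. The target is
$\Psi(P)=\int fp$. It is identified, by \eqref{eq:stable} below.
Throughout, $C$ denotes a constant that depends only on
$d,\RR,\alpha,\beta,c,L,f$ and on the tuning constants $\ell,T,\zeta$
introduced later, and $n$ exceeds such a constant.

\subsection{Canonical gradient}

\begin{defi}[Admissible pairs]
A pair $(p,\pi)$ is admissible if $c\le p\le1/c$ and $\pi$ is a mechanism
with $\pi_o\ge c/2$. We do not require $\int p=1$. Its conditional
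expectation operators and information operator are
\[
  E_rg=\frac{M_r(pg)}{M_rp},\qquad m=\sum_{r\in\RRb}\pi_rE_r .
\]
For a pair $(\hat p,\hat\pi)$ we write $\hat E_r$ and $\hat m$.
\end{defi}

\begin{lemma}[Inverse of the information operator]\label{lem:inverse}
For every admissible pair, $m$ is invertible on $L_2$, and
\[
  \|m^{-1}g\|_2\le C\|g\|_2,\qquad \|m^{-1}g\|_\infty\le C\|g\|_\infty .
\]
\end{lemma}

The first bound is classical. The second does not follow from the usual
Neumann series, since the direct bound on the norm of $I-m$ in
$L_\infty$ is $2\sup(1-\pi_o)$, which may exceed one. Both are proved in
Appendix~\ref{app:problem}.

In the MAR model without smoothness restrictions, the canonical gradient
of $\Psi$ is
\begin{equation}\label{eq:eif}
  D^*(P)(O)=(E_R\,\eta)(X_R)-\Psi(P),\qquad \eta=m^{-1}f
\end{equation}
\citep[see][Section 25.5.3]{rrz,vdv}. This function is a limit in $L_2(P)$
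of the scores $E_Rg$ of paths $p(1+tg)$ with $g$ smooth and centred. It is
therefore also the canonical gradient in $\MM(\alpha,\beta)$ at every law
where the bounds on $p$ and its derivatives are strict. We call an
estimator \emph{efficient} if it is asymptotically linear with influence
curve $D^*(P)$.

\section{Representation of the nuisance parameters by a fixed point
equation}\label{sec:fixed}

Let $(\hat p,\hat\pi)$ be an admissible pair and put
$\hat\omega=B(\hat p,\hat\pi)$. For a function $u$ and a contrast $v$,
define
\[
  J(u,v)=B(u,\hat\pi)+B(\hat p,v).
\]
This is the derivative of the observed density at $(\hat p,\hat\pi)$.

\begin{lemma}\label{lem:fixed}
The map $J$ is a bijection onto the arrays, both in $L_2$ and in
$L_\infty$. Its inverse $(u,v)=J^{-1}z$ has norm at most $C$ in both
spaces and is given by
\begin{equation}\label{eq:Jinv}
  u=\hat p\;\hat m^{-1}\Big(\sum_{r\in\RRb}\frac{z_r}{M_r\hat p}\Big),
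  \qquad v_r=\frac{z_r-\hat\pi_rM_ru}{M_r\hat p}.
\end{equation}
If $(p,\pi)$ is another admissible pair, $\omega=B(p,\pi)$ and
$\theta=(u,v)=(p-\hat p,\pi-\hat\pi)$, then
\begin{align}
  \theta&=J^{-1}\{\omega-\hat\omega-B(u,v)\},\label{eq:fixed}\\
  \|\theta\|_\infty&\le C\|\omega-\hat\omega\|_\infty .\label{eq:stable}
\end{align}
\end{lemma}

\begin{proof}
See Appendix~\ref{app:problem}.
\end{proof}

Write $J_Q^{-1}z$ for the first component of $J^{-1}z$. Since $\hat m$ is
self-adjoint for the weight $\hat p$, every bounded function $F$
satisfies
\begin{equation}\label{eq:adjoint}
  \int F\,J_Q^{-1}z=\langle g,z\rangle,\qquad g_r=\hat E_r\hat m^{-1}F .
\end{equation}

\begin{remark}[Second-order remainder]
Taking $F=f$ in \eqref{eq:adjoint} and using \eqref{eq:fixed} gives
\[
  \EE\,g_R(X_R)-\Psi(P)
  =\sum_{r\in\RRb}\int g_r\,(\pi_r-\hat\pi_r)(p-\hat p).
\]
This is the counterpart of the product remainder of \citet{rgv}. A
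first-order estimator needs it to be $o_P(n^{-1/2})$. With the usual rates
$n^{-\alpha/(2\alpha+d)}$ and $n^{-\beta/(2\beta+d^*)}$ for the two
factors, this leads to the condition $\alpha\beta>dd^*/4$. That condition
is stronger than ours and never holds for $\beta=0$. We instead estimate
the term $B(u,v)$ in \eqref{eq:fixed}, using \eqref{eq:fixed} itself.
\end{remark}

\section{Efficiency theorems and the smoothness threshold}\label{sec:thm}

Let $\hat\psi_n=\int f\hat p_n^*$ be the substitution estimator defined in
Section~\ref{sec:targeting}. It has a resolution parameter $k_n$ when
$\beta>0$, and a parameter $\zeta\in(0,1/4]$ when $\beta=0$. Write
$\PP_n$ for the empirical distribution and
\[
  \mathrm{Rem}_n(P)=\hat\psi_n-\Psi(P)-\PP_nD^*(P).
\]

\begin{thm}[Smooth mechanism]\label{thm:smooth}
Let $\alpha,\beta>0$.
\begin{enumerate}
\item[(a)] With $k_n=n$,
\[
  \sup_{P\in\MM(\alpha,\beta)}\EE_P\{\hat\psi_n-\Psi(P)\}^2
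  \le C\big(n^{-1}+n^{-2(\alpha+\beta)/d^*}\big).
\]
\item[(b)] If $\alpha+\beta>d^*/2$ and $k_n=n/\log n$, then
\[
  \sup_{P\in\MM(\alpha,\beta)}n\,\EE_P\,\mathrm{Rem}_n(P)^2\to0 .
\]
\end{enumerate}
\end{thm}

\begin{thm}[Unrestricted mechanism]\label{thm:rough}
Let $\beta=0$ and $\alpha>d^*/2$, and choose $\zeta$ so that
$(1-2\zeta)\alpha>d^*/2$. Then
\[
  \sup_{P\in\MM(\alpha,0)}\EE_P\{\hat\psi_n-\Psi(P)\}^2\le C/n ,
\]
and $n\,\EE_P\,\mathrm{Rem}_n(P)^2\to0$ for every $P\in\MM(\alpha,0)$.
\end{thm}

A converse requires that the missing coordinates matter for the target.

\begin{assumption}[Relevance]\label{ass:rel}
The function $f$ is continuous, and for some $r\in\RR$ with $|r|=d^*$ it
is not an $r$-function.
\end{assumption}

\begin{thm}[Lower bound]\label{thm:lower}
Let $\alpha>0$, $\beta\ge0$ and $s=\alpha+\beta<d^*/2$. Under
Assumption~\ref{ass:rel} there is $c_1>0$ such that, for all large $n$ and
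every estimator $\tilde\psi_n$,
\[
  \sup_{P\in\MM(\alpha,\beta)}
  P\big\{|\tilde\psi_n-\Psi(P)|\ge c_1n^{-2s/(2s+d^*)}\big\}\ge\tfrac14 .
\]
\end{thm}

Theorems~\ref{thm:smooth} and~\ref{thm:rough} are proved in
Appendix~\ref{app:algorithm}, and Theorem~\ref{thm:lower} in
Appendix~\ref{app:lower}. Since $2s/(2s+d^*)<1/2$ when $s<d^*/2$, they
have the following consequence.

\begin{cor}[Smoothness threshold]
Under Assumption~\ref{ass:rel}, and for $\alpha,\beta>0$, there is an
estimator of $\Psi$ that is root-$n$ consistent uniformly over
$\MM(\alpha,\beta)$ if and only if $\alpha+\beta\ge d^*/2$. For $\beta=0$
there is one if $\alpha>d^*/2$, and none if $\alpha<d^*/2$.
\end{cor}

\section{Initial estimation of nuisance parameters}\label{sec:initial}

For a dyadic number $h=2^{-i}$, partition the cube into cells of side $h$.
Let $\Pi^{h,j}$ be the orthogonal projection onto the functions that are,
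on each cell, polynomials of degree at most $j$ in each coordinate. On
$r$-functions it has a kernel $K_r^{h,j}(x_r,y_r)$. For a subsample $S$,
let $\Pi^{h,j}\PP_S$ be the array with entries
\[
  x\mapsto\frac1{|S|}\sum_{i\in S}\one\{R_i=r\}K_r^{h,j}(x_r,X_{i,r}).
\]
Its expectation is $\Pi^{h,j}\omega$.

For $y\ge1$, let $[y]$ be the smallest dyadic number that is at least
$1/y$. Put $b=[n^{1/(2d)}]$. When $\beta>0$, take
$\sqrt n\le k_n\le n$ and set
\[
  h=[k_n^{1/d^*}],\qquad \gamma=\min(\alpha,\beta,1)/(8d),\qquad
  \rho_n=h^{\alpha+\beta}.
\]
When $\beta=0$, set
\[
  h=[n^{(1-\zeta)/d^*}],\quad H=[n^{(1-2\zeta)/d^*}],\quad
  \gamma=\zeta\min(\alpha,1)/(4d),\quad \rho_n=H^\alpha .
\]
Write $\eps=n^{-\gamma}$. In both cases $h\le b$, $nh^{d^*}\ge1$ and
$\rho_n\le C\eps$. In the second case we also have $h\le H\le b$ and
$h/H\le C\eps$.

Fix integers $T\ge1/\gamma$ and $\ell\ge\max(\alpha,\beta)$. Split the
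sample into $V=2^T$ folds $S_0,\dots,S_{V-1}$ of equal size, discarding
fewer than $V$ observations. The initial estimator uses $S_0$ only.

Let $(\hat p,\hat\pi)$ be a measurable minimizer of
\[
  \|B(p',\pi')-\Pi^{b,0}\PP_{S_0}\|_\infty
\]
over the admissible pairs $(p',\pi')$ that are constant on cells of side
$b$. These pairs form a compact subset of a Euclidean space. If $\beta=0$,
we then replace the mechanism by
\[
  \hat\pi_r=\frac{(\Pi^{h,0}\PP_{S_0})_r}{M_r\hat p}\quad(r\in\RR),
  \qquad \hat\pi_o=1-\sum_{r\in\RR}\hat\pi_r ,
\]
provided that the new pair is admissible. In all cases $(\hat p,\hat\pi)$
is admissible and constant on cells of side $h$. From now on
$\theta=(u,v)=(p-\hat p,\pi-\hat\pi)$ is its error.

\begin{lemma}\label{lem:initial}
There is an event $\mathcal E_n$, determined by $S_0$ and of probability
at least $1-Cn^{-2}$, on which $\|u\|_\infty\le C\eps$ and
\[
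  \|v\|_\infty\le C\eps\ \text{ if }\beta>0,\qquad
  \|\Pi^{h,0}v\|_\infty\le C\eps\ \text{ if }\beta=0 .
\]
\end{lemma}

The proof is in Appendix~\ref{app:algorithm}. Only a polynomial rate is
needed here, however slow.

\section{Targeting algorithm}\label{sec:targeting}

For $t=0,\dots,T$, define
\[
  \Pi_t=\Pi^{h,(T+1-t)\ell},\qquad
  U_t=\begin{cases}\Pi_t&\text{if }\beta>0,\\
  \Pi^{H,\ell}&\text{if }\beta=0.\end{cases}
\]
The range of $U_t$ lies in that of $\Pi_t$. The degree falls by $\ell$ at
each step, because a given number of moments of a product depends on more
moments of its factors.

\subsection{Updating the two factors}

A correction of level $0$ is the pair $(0,0)$. Suppose that
$(\tilde u',\tilde v')$ and $(\tilde u'',\tilde v'')$ are corrections of
level $t-1$ computed from disjoint sets of folds, and let $S$ be a further
fold. Form the residual
\begin{equation}\label{eq:residual}
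  z=\Pi_t\PP_S-\hat\omega-\Pi_tB(\tilde u',\tilde v'').
\end{equation}
The correction $\tilde\theta_t=(\tilde u_t,\tilde v_t)$ of level $t$ is
obtained from the two updates in \eqref{eq:Jinv}:
\begin{equation}\label{eq:update}
  (\check u,\tilde v_t)=J^{-1}z,\qquad \tilde u_t=U_t\check u .
\end{equation}
The density correction in \eqref{eq:residual} is independent of the
mechanism correction that multiplies it. Their product is thus unbiased
for the product of their means.

\subsection{Iterating the targeting steps}

A correction of level $T$ uses $2^T-1$ folds, placed at the nodes of a
binary tree. We compute it from $S_1,\dots,S_{V-1}$, with $S_1$ at the
root, and form $\hat p+\tilde u_T$. We repeat the construction, including
the initial estimator, for the $V$ cyclic shifts of the fold labels. The
average of the $V$ results is $\hat p_n^*$.

The next two lemmas concern a single shift. Expectations and variances are
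conditional on $S_0$, and $\bar\theta_t=(\bar u_t,\bar v_t)$ denotes the
mean of a correction of level $t$. Both are proved in
Appendix~\ref{app:algorithm}.

\begin{lemma}[Bias]\label{lem:bias}
On $\mathcal E_n$, for $t=0,\dots,T$,
\[
  \|\bar u_t-U_tu\|_\infty\le C(\rho_n+\eps^{(t+1)/2}),\qquad
  \|\bar v_t-\Pi_tv\|_\infty\le C(\rho_n+\eps^{t/2}).
\]
\end{lemma}

\begin{lemma}[Variance]\label{lem:variance}
For every value of the initial estimator and every $t\le T$, we have
$\|\bar\theta_t\|_\infty\le C$, and
\begin{equation}\label{eq:linvar}
  \Var\langle g,\tilde\theta_t\rangle\le C\|g\|_2^2/n
\end{equation}
for all tuples $g$ in $L_2$. If $\tilde u'$ and $\tilde v''$ come from
independent corrections of level $t$, then every array $g$ satisfies
\begin{equation}\label{eq:prodvar}
  \Var\langle g,B(\tilde u',\tilde v'')\rangle
  \le\frac Cn\sum_{r\in\RRb}\int g_r^2
  \Big(\bar v_{t,r}^2+\bar u_t^2+\frac1{nh^{d^*}}\Big).
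\end{equation}
\end{lemma}

There may be far more than $n$ cells in the cube, so $\tilde u_t$ need not
be accurate at any point. This does no harm, because $B$ is linear in the
density. Pointwise control is needed only for the mechanism, and the
mechanism is determined by functions of at most $d^*$ coordinates.

\section{Inference for the targeted substitution estimator}
\label{sec:inference}

For each shift let $g_r=\hat E_r\hat m^{-1}U_Tf$, and compute the empirical
variance of $g_R(X_R)$ over the root fold. Let $\hat\sigma_n^2$ be the
average of these $V$ numbers.

\begin{cor}\label{cor:ci}
In the setting of Theorem~\ref{thm:smooth}(b) or of
Theorem~\ref{thm:rough}, suppose that $PD^*(P)^2>0$. Then
$\sqrt n\{\hat\psi_n-\Psi(P)\}/\hat\sigma_n$ converges in distribution to
$\mathcal N(0,1)$.
\end{cor}

The estimator $\hat p_n^*$ does not depend on $f$. It is therefore
efficient for any finite collection of such means at once. By the delta
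method, the same holds for correlations and least squares regression
coefficients of the full data.

\section{Discussion}\label{sec:discussion}

We have located the root-$n$ threshold for non-monotone MAR data. It
depends on the family of patterns only through its largest incomplete
member, and above it the information bound is attained. The remainder has
a product structure, as in \citet{rgv}, and the argument
applies it repeatedly and to both factors of the likelihood.

Several questions are not settled here. On the line $\alpha+\beta=d^*/2$
we prove the root-$n$ rate for $\beta>0$ but not efficiency, and the point
$(\alpha,\beta)=(d^*/2,0)$ is undecided. Below the threshold, the rates in
Theorems~\ref{thm:smooth}(a) and~\ref{thm:lower} do not match. We assume
smoothness of the whole density, whereas for a single incomplete pattern
\citet{liu} need it only for one regression function.

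The estimator is designed to establish what is possible. Its number of
folds is fixed but large, $\hat p_n^*$ may take negative values, and we
have not studied its behaviour in finite samples.

\appendix

\section{Analysis of the estimation problem}\label{app:problem}

\subsection{Proof of Lemma~\ref{lem:inverse}}

Because $\pi_r$ is an $r$-function,
\[
  \int p\,g_1\,mg_2=\sum_{r\in\RRb}\int p\,\pi_r(E_rg_1)(E_rg_2).
\]
Hence $m$ is bounded and self-adjoint for the weight $p$. The term $r=o$
gives $\int p\,g\,mg\ge(c/2)\int pg^2$. This proves invertibility and the
$L_2$ bound.

Now let $g$ be bounded and put $\eta=m^{-1}g$. For $s\subseteq o$, define
\[
  N_s=\big\|M_s(\eta^2)\big\|_\infty^{1/2}.
\]
Then $N_\emptyset=\|\eta\|_2\le C\|g\|_\infty$ and $N_o=\|\eta\|_\infty$.
Multiply the equation $m\eta=g$ by $p\eta$ and apply $M_s$:
\begin{equation}\label{eq:slice}
  \sum_{r\in\RRb}M_s(p\,\eta\,\pi_rE_r\eta)=M_s(p\,\eta\,g).
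\end{equation}
All terms, and $M_s(\eta^2)$, are finite almost everywhere because
$\eta\in L_2$.

If $r\supseteq s$, then $M_s=M_sM_r$, and the $r$th term in
\eqref{eq:slice} equals $M_s\{(M_rp)\pi_r(E_r\eta)^2\}\ge0$. For $r=o$ it
is at least $(c^2/2)M_s(\eta^2)$.

If $r\not\supseteq s$, we use $(E_r\eta)^2\le c^{-2}M_r(\eta^2)$ and
$M_sM_r=M_{r\cap s}$. By the Cauchy--Schwarz inequality, the $r$th term is
at most $c^{-2}\{M_s(\eta^2)\}^{1/2}N_{r\cap s}$ in absolute value.

The right side of \eqref{eq:slice} is at most
$c^{-1}\{M_s(\eta^2)\}^{1/2}\|g\|_\infty$. Dividing by
$\{M_s(\eta^2)\}^{1/2}$ where it is positive gives
\[
  N_s\le C\Big(\|g\|_\infty+\sum_{r\not\supseteq s}N_{r\cap s}\Big).
\]
Each $r\cap s$ in the sum is a proper subset of $s$. Induction on $|s|$
yields $N_o\le C\|g\|_\infty$. \qed

\subsection{Proof of Lemma~\ref{lem:fixed}}

The equation $J(u,v)=z$ says that $\hat\pi_rM_ru+v_rM_r\hat p=z_r$ for all
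$r\in\RRb$. This is the formula for $v_r$ in \eqref{eq:Jinv}. Since
$M_ru/M_r\hat p=\hat E_r(u/\hat p)$, the resulting array $v$ is a contrast
if and only if
\[
  \hat m(u/\hat p)=\sum_{r\in\RRb}z_r/M_r\hat p .
\]
Lemma~\ref{lem:inverse} now gives bijectivity, \eqref{eq:Jinv} and the norm
bounds.

For two factors, the Duhamel identity is the telescoping formula
\begin{equation}\label{eq:duhamel}
  B(p,\pi)-B(\hat p,\hat\pi)=B(p-\hat p,\hat\pi)+B(p,\pi-\hat\pi).
\end{equation}
Its right side equals $J\theta+B(u,v)$, which proves \eqref{eq:fixed}. The
right side is also the image of $\theta$ under the map $J$ that belongs to
the mixed pair $(p,\hat\pi)$. That pair is admissible, so the bound on its
inverse proves \eqref{eq:stable}. \qed

\section{Analysis of the targeting algorithm}\label{app:algorithm}

\subsection{Properties of the projections}

We use the following elementary facts for a fixed degree $j$. They hold on
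every dyadic grid.
\begin{enumerate}
\item[(P1)] The norm of $\Pi^{h,j}$ on $L_\infty$ is at most $C$, and
$\int K_r^{h,j}(x_r,y_r)^2dy_r\le Ch^{-|r|}$. This follows by rescaling a
product basis of Legendre polynomials.
\item[(P2)] If $g\in\HH^s(L')$ and $j\ge\lceil s\rceil-1$, then
$\|g-\Pi^{h,j}g\|_\infty\le CL'h^s$. This follows from Taylor's theorem and
(P1). Adding to $g$ a function that is constant on cells does not change
the left side.
\item[(P3)] The projection $\Pi^{h,j}$ is a tensor product of univariate
projections that preserve constants. It therefore commutes with every
$M_r$, and it maps arrays to arrays and contrasts to contrasts. It also
commutes with multiplication by functions that are constant on cells.
\item[(P4)] If $a$ is in the range of $\Pi^{h,\ell}$ and $j'\ge j+\ell$,
then $\Pi^{h,j}\{a\,(g-\Pi^{h,j'}g)\}=0$ for all $g\in L_2$. Indeed, the
product of $a$ with any function in the range of $\Pi^{h,j}$ lies in the
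range of $\Pi^{h,j'}$.
\end{enumerate}
The initial estimator is constant on cells of side $h$. By (P3) and
\eqref{eq:Jinv}, $\Pi^{h,j}$ commutes with $\hat E_r$, $\hat m^{-1}$ and
$J^{-1}$, and it fixes $\hat\omega$. In particular,
\eqref{eq:update} shows that $\tilde\theta_t$ lies in the range of $\Pi_t$.

\subsection{Proof of Lemma~\ref{lem:initial}}

Each value of $\Pi^{b,0}\PP_{S_0}$ is an average of $|S_0|\ge n/(2V)$
independent variables, bounded by $\sqrt n$ and with variance at most
$C\sqrt n$. There are at most $C\sqrt n$ such values. By Bernstein's
inequality,
\[
  \|\Pi^{b,0}\PP_{S_0}-\Pi^{b,0}\omega\|_\infty\le n^{-1/8}
\]
outside an event of probability at most $C\sqrt n\exp(-n^{1/4}/C)$.

The pair $(p^b,\pi^b)=\Pi^{b,0}(p,\pi)$ is admissible. Moreover,
\[
  \Pi^{b,0}\omega-B(p^b,\pi^b)=\Pi^{b,0}B(p-p^b,\pi),
\]
which has supremum norm at most $Cb^{\min(\alpha,1)}$. By the minimizing
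property and \eqref{eq:stable},
\[
  \|(\hat p,\hat\pi)-(p^b,\pi^b)\|_\infty
  \le C(b^{\min(\alpha,1)}+n^{-1/8})\le C\eps .
\]
Together with (P2), this proves the bound on $u$, and the bound on $v$
when $\beta>0$.

Let $\beta=0$. For $r\in\RR$ we have $h^{-|r|}\le n^{1-\zeta}$. The same
argument shows that $(\Pi^{h,0}\PP_{S_0})_r$ is uniformly within
$n^{-\zeta/4}$ of $\Pi^{h,0}\omega_r$, outside an event of probability at
most $Cn\exp(-n^{\zeta/2}/C)$. Also,
\[
  \frac{\Pi^{h,0}\omega_r}{M_r\hat p}-\Pi^{h,0}\pi_r
  =\Pi^{h,0}\Big(\pi_r\frac{M_ru}{M_r\hat p}\Big),
\]
which is at most $C\eps$ in absolute value. The proposed mechanism is thus
within $C\eps$ of $\Pi^{h,0}\pi$. Its incomplete entries are nonnegative,
and $\Pi^{h,0}\pi_o\ge c$. Hence it is admissible for large $n$, and
$\|\Pi^{h,0}v\|_\infty\le C\eps$. \qed

\subsection{Proof of Lemma~\ref{lem:bias}}

By independence, the mean of the residual \eqref{eq:residual} is
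\begin{equation}\label{eq:meanz}
  \Pi_t\{\omega-\hat\omega-B(\bar u_{t-1},\bar v_{t-1})\}.
\end{equation}
Apply $\Pi_t$ to \eqref{eq:fixed} and subtract. With
\[
  \Delta_t=\Pi_t\{B(u,v)-B(\bar u_{t-1},\bar v_{t-1})\},
\]
and since $U_t\Pi_t=U_t$, we obtain
\begin{equation}\label{eq:errors}
  \bar u_t-U_tu=U_tJ_Q^{-1}\Delta_t,\qquad
  \bar v_t-\Pi_tv=\text{second component of }J^{-1}\Delta_t .
\end{equation}
Let $a_t$ and $e_t$ be the supremum norms of these two differences.

\paragraph{The case $\beta>0$.}
Consider the bilinear map
\[
  \Lambda(u_1,v_1)=\Pi_t\{B(u_1,v_1)-B(\Pi_{t-1}u_1,\Pi_{t-1}v_1)\}.
\]
The degree of $\Pi_{t-1}$ exceeds that of $\Pi_t$ by $\ell$. By (P3) and
(P4), $\Lambda$ vanishes whenever one of its arguments is in the range of
$\Pi^{h,\ell}$. Therefore
\[
  \Lambda(u,v)=\Lambda(u-\Pi^{h,\ell}u,\;v-\Pi^{h,\ell}v),
\]
and (P1) and (P2) give $\|\Lambda(u,v)\|_\infty\le Ch^{\alpha+\beta}$.

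Put $\xi_t=a_t+e_t$. On $\mathcal E_n$ we have
$\|\Pi_{t-1}\theta\|_\infty\le C\eps$, so that
\[
  \|B(\Pi_{t-1}u,\Pi_{t-1}v)-B(\bar u_{t-1},\bar v_{t-1})\|_\infty
  \le C\xi_{t-1}(\eps+\xi_{t-1}).
\]
By \eqref{eq:errors},
$\xi_t\le C\{\rho_n+\xi_{t-1}(\eps+\xi_{t-1})\}$. As $\xi_0\le C\eps$ and
$\rho_n\le C\eps$, induction gives $\xi_t\le C(\rho_n+\eps^{t+1})$. This
implies both claims.

\paragraph{The case $\beta=0$.}
Write $U=\Pi^{H,\ell}$ and $\bar\Pi=\Pi^{h,0}$. Now $v$ is bounded but need
not be small. We first show that, on $\mathcal E_n$,
\begin{equation}\label{eq:contract}
  \|UJ_Q^{-1}B(w,v)\|_\infty\le C\eps\|w\|_\infty
  \qquad\text{for all $w$ in the range of $U$.}
\end{equation}
On each cell of side $H$, the gradient of such a $w$ is at most
$C\|w\|_\infty/H$, by equivalence of norms on polynomials of fixed degree.
Hence
\begin{equation}\label{eq:osc}
  \|w-\bar\Pi w\|_\infty\le C(h/H)\|w\|_\infty .
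\end{equation}
The kernel $K_o^{H,\ell}(x,\cdot)$ is in the range of $U$, is bounded by
$CH^{-d}$, and is supported on one cell of side $H$. Applying
\eqref{eq:osc} to it, and using that $\bar\Pi$ is self-adjoint, gives
\[
  \|U(y-\bar\Pi y)\|_\infty\le C(h/H)\|y\|_\infty
\]
for every bounded function $y$. Take $y=J_Q^{-1}B(w,v)$. Then
$\|y\|_\infty\le C\|w\|_\infty$ and
\[
  \bar\Pi y=J_Q^{-1}\big\{B(\bar\Pi w,\bar\Pi v)
  +\bar\Pi B(w-\bar\Pi w,v)\big\}.
\]
Since $\|\bar\Pi v\|_\infty\le C\eps$ and $h/H\le C\eps$, this proves
\eqref{eq:contract}.

The function $\bar u_{t-1}$ is in the range of $U$, and so in that of
$\Pi^{h,\ell}$. By (P4), $\Pi_tB(\bar u_{t-1},v-\Pi_{t-1}v)=0$. Thus
\[
  \Delta_t=\Pi_t\big\{B(u-Uu,v)+B(Uu-\bar u_{t-1},v)
  +B(\bar u_{t-1},\Pi_{t-1}v-\bar v_{t-1})\big\}.
\]
The three terms are bounded by $C\rho_n$, $Ca_{t-1}$ and
$C(\eps+a_{t-1})e_{t-1}$, respectively. For the first bound we used (P2)
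and the fact that $\hat p$ is constant on cells of side $H$. Because
$UJ_Q^{-1}\Pi_t=UJ_Q^{-1}$, inequality \eqref{eq:contract} applies to the
contribution of the middle term to $a_t$. It follows that
\begin{align*}
  a_t&\le C\{\rho_n+\eps a_{t-1}+(\eps+a_{t-1})e_{t-1}\},\\
  e_t&\le C\{\rho_n+a_{t-1}+(\eps+a_{t-1})e_{t-1}\}.
\end{align*}
We start from $a_0\le C\eps$ and $e_0\le C$. A first induction gives
$a_t\le C\eps$ and $e_t\le C$ for all $t\le T$. Hence
\[
  a_t\le C\{\rho_n+\eps(a_{t-1}+e_{t-1})\},\qquad
  e_t\le C(\rho_n+a_{t-1}+\eps e_{t-1}),
\]
and a second induction gives the stated bounds. \qed

\subsection{Proof of Lemma~\ref{lem:variance}}

The bound $\|\bar\theta_t\|_\infty\le C$ follows by induction from
\eqref{eq:meanz}, (P1) and Lemma~\ref{lem:fixed}. Inequality
\eqref{eq:linvar} is trivial at level $0$. We show that \eqref{eq:linvar}
at level $t$ implies \eqref{eq:prodvar} at level $t$, and that this implies
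\eqref{eq:linvar} at level $t+1$.

For $r\in\RR$, the function $\tilde v_{t,r}$ is an $r$-function in the
range of $\Pi_t$. Its value at $x$ is therefore its inner product with the
kernel of $\Pi_t$ on $r$-functions. By (P1) and \eqref{eq:linvar},
\begin{equation}\label{eq:pointwise}
  \Var\tilde v_{t,r}(x)\le C/(nh^{d^*}).
\end{equation}
The same bound holds for $r=o$, because
$\tilde v_{t,o}=-\sum_{r\in\RR}\tilde v_{t,r}$.

For an array $g$ we have
\[
  \langle g,B(\tilde u',\tilde v'')\rangle
  =\int\Big(\sum_{r\in\RRb}g_r\tilde v''_r\Big)\tilde u' .
\]Given $\tilde v''$, the variance of this quantity is at most
$Cn^{-1}\sum_r\int g_r^2(\tilde v''_r)^2$, by \eqref{eq:linvar}. The
expectation of that bound is controlled by \eqref{eq:pointwise}. The
conditional mean is $\sum_r\int(g_r\bar u_t)\tilde v''_r$, which has
variance at most $Cn^{-1}\sum_r\int g_r^2\bar u_t^2$, again by
\eqref{eq:linvar}. Adding the two contributions proves
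\eqref{eq:prodvar}.

At level $t+1$, the $L_2$ bound on $J^{-1}$ gives
$\langle g,\tilde\theta_{t+1}\rangle=\langle g',z\rangle$. Here $g'$ is an
array in the range of $\Pi_{t+1}$ that depends only on $g$ and $S_0$, and
$\|g'\|_2\le C\|g\|_2$. The two random terms of $z$ are independent. The
first contributes the average of $g'_R(X_R)$ over a fold, whose variance is
at most $C\|g'\|_2^2/n$ because $\omega$ is bounded. The second contributes
at most $C\|g'\|_2^2/n$, by \eqref{eq:prodvar}, the boundedness of
$\bar\theta_t$, and $nh^{d^*}\ge1$. \qed

\subsection{Proofs of Theorems~\ref{thm:smooth} and~\ref{thm:rough} and of
Corollary~\ref{cor:ci}}

Consider one shift, and write $\hat\psi^{(1)}=\int f(\hat p+\tilde u_T)$.
Let $U=U_T$ and $g_r=\hat E_r\hat m^{-1}Uf$. The array $g$ lies in the
range of $\Pi_T$, and $\|g\|_\infty\le C$. By \eqref{eq:adjoint},
$\int f\tilde u_T=\langle g,z\rangle$, where $z$ is the residual at the
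root. Centring at the mean given $S_0$, we obtain
\begin{equation}\label{eq:decomp}
  \hat\psi^{(1)}-\Psi(P)-\PP_{S_1}D^*(P)=I_1+I_2-I_3,
\end{equation}
where
\begin{align*}
  I_1&=\int f(\bar u_T-Uu)-\int(f-Uf)(u-Uu),\\
  I_2&=(\PP_{S_1}-P)\{(g_R-E_R\eta)(X_R)\},\\
  I_3&=\langle g,B(\tilde u',\tilde v'')-B(\bar u_{T-1},\bar v_{T-1})\rangle .
\end{align*}

On $\mathcal E_n$, Lemma~\ref{lem:bias} and (P2) give
$|I_1|\le C(\rho_n+\eps^{(T+1)/2})$. The choice $T\ge1/\gamma$ ensures that
$n\eps^{T+1}\le\eps$.

For $I_2$, note that
\begin{align*}
  \hat m^{-1}Uf-\eta&=\hat m^{-1}\{Uf-f+(m-\hat m)\eta\},\\
  (m-\hat m)\eta&=\sum_{r\in\RRb}v_rE_r\eta
  +\sum_{r\in\RRb}\hat\pi_r(E_r-\hat E_r)\eta .
\end{align*}
Lemma~\ref{lem:inverse} shows that $\eta$ is bounded, and hence
$\|(E_r-\hat E_r)\eta\|_\infty\le C\|u\|_\infty$. It follows that
\begin{equation}\label{eq:gconv}
  \|g_r-E_r\eta\|_2\le C(\|f-Uf\|_2+\|u\|_\infty+\|v\|_2).
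\end{equation}
The conditional second moment of $I_2$ is at most $C/n$ times the square of
the right side.

For $I_3$, inequality \eqref{eq:prodvar} and $\|g\|_\infty\le C$ give
\[
  n\,\EE(I_3^2\mid S_0)\le
  C\big\{\|\bar\theta_{T-1}\|_2^2+(nh^{d^*})^{-1}\big\}.
\]
On $\mathcal E_n$, Lemma~\ref{lem:bias} and $T\ge3$ imply
$\|\bar\theta_{T-1}\|_2\le\|v\|_2+C\eps$. By Lemma~\ref{lem:initial}, and
since $\hat\pi$ is constant on cells of side $h$, we also have
$\|v\|_2\le\|\pi-\Pi^{h,0}\pi\|_2+C\eps$ on that event.

Outside $\mathcal E_n$, the conditional second moment of \eqref{eq:decomp}
is bounded, by Lemma~\ref{lem:variance}. That event therefore contributes
at most $Cn^{-2}$ to the second moment.

Now average \eqref{eq:decomp} over the $V$ shifts. Each fold is the root
exactly once, and the discarded observations change $\PP_nD^*(P)$ by at
most $C/n$. By Minkowski's inequality,
\begin{equation}\label{eq:master}
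  n\,\EE_P\,\mathrm{Rem}_n(P)^2\le C\Big\{n\rho_n^2+\eps+\frac1{nh^{d^*}}
  +\|f-Uf\|_2^2+\|\pi-\Pi^{h,0}\pi\|_2^2\Big\}.
\end{equation}

Let $\beta>0$. Then $\rho_n\le Ck_n^{-(\alpha+\beta)/d^*}$ and
$(nh^{d^*})^{-1}\le k_n/n$. The last two terms in \eqref{eq:master} tend to
zero uniformly over the model, by (P2). As $D^*(P)$ is uniformly bounded,
the two choices of $k_n$ give the two parts of Theorem~\ref{thm:smooth}.

Let $\beta=0$. Then $n\rho_n^2\to0$ by the choice of $\zeta$, and
$(nh^{d^*})^{-1}\le n^{-\zeta}$. The last two terms in \eqref{eq:master}
are uniformly bounded. They tend to zero for each fixed $P$, since dyadic
step functions are dense in $L_2$. This proves Theorem~\ref{thm:rough}.

In both settings the right side of \eqref{eq:gconv} tends to zero in
probability. Since $g$ is bounded and independent of the root fold,
Chebyshev's inequality gives $\hat\sigma_n^2\to PD^*(P)^2$ in probability.
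Corollary~\ref{cor:ci} follows from the central limit theorem. \qed

\section{Lower bound}\label{app:lower}

We prove Theorem~\ref{thm:lower} by comparing two mixtures, following
\citet{robins09}. Let $r$ be the pattern in Assumption~\ref{ass:rel}, and
write $x=(z,y)$ with $z=x_r$. All patterns other than $r$ and $o$ are given
probability zero.

\subsection{Construction of the priors}

By Assumption~\ref{ass:rel}, there is a smooth function $\chi(y)$ with
$\int\chi=0$ and $|\chi|\le1$ such that
\[
  F(z)=\int f(z,y)\chi(y)\,dy
\]
is bounded below by a positive constant on some cube $Z$. Put
$\delta=n^{-2/(2s+d^*)}$, so that $n\delta^{d^*}\le1$. Choose
$k\asymp\delta^{-d^*}$ disjoint subcubes of $Z$ of side $\delta$. On the
$j$th of them let $\phi_j$ be a rescaled copy of a fixed nonzero smooth
function, bounded by one and compactly supported in the open unit cube.
With independent random signs $\lambda_j$, let
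$\Phi=\sum_j\lambda_j\phi_j$.

For amplitudes $A,A'\ge0$, define
\[
  \pi_o=\frac{1+A\Phi}2,\qquad \pi_r=\frac{1-A\Phi}2,\qquad
  p=1+\chi(y)\frac{A'\Phi(z)}{1+A\Phi(z)} .
\]
The first prior uses $A_1=\tau\delta^\beta$ and $A_1'=\tau\delta^\alpha$.
The second prior, indexed by $0$, is the same except that the smaller of
the two amplitudes is set to zero. Derivatives of order $i$ of $\Phi$ and
of $\Phi/(1+A\Phi)$ are at most $C\delta^{-i}$. Hence, for a small constant
$\tau\le1/4$, both priors are supported on $\MM(\alpha,\beta)$.

\subsection{Separation of the targets}

We have
\[
  \Psi=\int f+\sum_{j=1}^k\int F\,
  \frac{A'\lambda_j\phi_j}{1+A\lambda_j\phi_j}.
\]
Its prior mean is
\[
  \int f-AA'\sum_{j=1}^k\int\frac{F\phi_j^2}{1-A^2\phi_j^2}.
\]
The two prior means therefore differ by at least
$A_1A_1'/C=\tau^2\delta^s/C$. Both prior variances are at most
$C(A_1')^2\delta^{d^*}$. This is $o(\delta^{2s})$, since $2\beta<d^*$.

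\subsection{Distance between the mixtures}

Let $P^\circ$ be the law with $A=A'=0$. Each of the laws above has density
$1+\Phi(z)\xi$ with respect to $P^\circ$, where
\[
  \xi=A\,(2\cdot\one\{R=o\}-1)+A'\chi(y)\one\{R=o\}.
\]
The variable $z$ is always observed and is uniform under every law, and
$\xi$ has mean zero given $z$ under $P^\circ$. Denote the two versions of
$\xi$ by $\xi_1$ and $\xi_0$. Both are bounded by
$2\max(A_1,A_1')\le1/2$, and $|\xi_1-\xi_0|\le\min(A_1,A_1')$.

Condition on $z_1,\dots,z_n$. Each mixture is then a product over the
subcubes. If subcube $j$ contains $N$ observations, its likelihood ratio
under prior $i\in\{0,1\}$ is
\[
  L_i=\sum_{I:\,|I|\text{ even}}\ \prod_{l\in I}\phi_j(z_l)\xi_i(O_l)
  \ \ge\ 2^{-N},
\]
where $I$ ranges over subsets of these observations. The lower bound holds
because $L_i$ is an average of two products of $N$ factors, each at least
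$1/2$.

The terms of $L_1-L_0$ for different $I$ are orthogonal under $P^\circ$.
The term for $I=\emptyset$ is zero. By telescoping, each other term is at
most $2NA_1A_1'$ in absolute value. Therefore
\[
  \int(\sqrt{L_1}-\sqrt{L_0})^2dP^\circ
  \le2^N\int(L_1-L_0)^2dP^\circ
  \le4N^24^N(A_1A_1')^2\,\one\{N\ge2\}.
\]
The count $N$ is binomial with parameters $n$ and $\delta^{d^*}$, so
\[
  \EE\big[N^24^N\one\{N\ge2\}\big]
  \le\sum_{i\ge2}\frac{i^24^i(n\delta^{d^*})^i}{i!}
  \le C(n\delta^{d^*})^2 .
\]
The squared Hellinger distance is subadditive over products. Summing over
subcubes and averaging over $z_1,\dots,z_n$, we find that the squared
Hellinger distance between the two mixtures is at most
\[
  Ck\,n^2\delta^{2d^*}\tau^4\delta^{2s}
  \le C\tau^4n^2\delta^{2s+d^*}=C\tau^4 ,
\]
where $C$ does not depend on $\tau$. Choose $\tau$ so small that their
total variation distance is at most $1/4$.

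Given $\tilde\psi_n$, consider the test that selects the prior whose mean
is nearer to $\tilde\psi_n$. Its two error probabilities sum to at least
$3/4$. Let $\Gamma\ge\tau^2\delta^s/C$ be the distance between the prior
means. By Chebyshev's inequality, $\Psi$ lies within $\Gamma/4$ of its
prior mean with probability tending to one under either prior. On that
event, an error of the test implies
$|\tilde\psi_n-\Psi|\ge\Gamma/4$. This inequality therefore has
probability at least $3/8-o(1)$ under one of the two priors, and hence
under some law in the model. Since $\delta^s=n^{-2s/(2s+d^*)}$, the theorem
follows. \qed

\end{document}
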